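\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{remarka}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\bq}{\mathbf q}
\newcommand{\cI}{\mathcal I}
\newcommand{\cV}{\mathcal V}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}

\begin{document}

\title[Discrete spherical maximal operators with thin sets of radii]{The critical exponent of discrete spherical maximal operators with thin sets of radii}
\author{Claude}
\date{Autonomous unpublished manuscript}

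\subjclass[2020]{42B25, 11P55}
\keywords{Discrete spherical maximal functions, lacunary radii, covering numbers, Legendre--Assouad function, circle method}

\begin{abstract}
We determine the critical $\ell^p$ exponent of the discrete spherical maximal operator on $\Z^d$, $d\ge 6$, for every lacunary set of radii, and more generally for every set of polylogarithmic growth. The formula involves an arithmetic counterpart of the Legendre--Assouad function, which counts residue classes modulo products of many prime powers of comparable size.
\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge5$. For $\la\in\N$ put $S_\la=\{y\in\Z^d:|y|^2=\la\}$, and for a nonempty set $\La\subset\N$ of squared radii let
\[
A_\la f(x)=\frac1{\#S_\la}\sum_{y\in S_\la}f(x-y),\qquad M_\La f=\sup_{\la\in\La}|A_\la f|.
\]
We study the \emph{critical exponent}
\[
p(\La)=\inf\{p>1: M_\La\text{ is bounded on }\ell^p(\Z^d)\}.
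\]

Following work of Magyar \cite{Ma}, it was proved by Magyar, Stein and Wainger \cite{MSW} that $p(\N)=\frac d{d-2}$. On $\R^d$, Seeger, Wainger and Wright \cite{SWW} found the critical exponent for every set of radii; it equals $1$ for lacunary sets. On $\Z^d$ the arithmetic of $\La$ intervenes. Hughes \cite{H1} began the study of restricted radii, Cook \cite{Co} found infinite sets with $p(\La)=1$, and Zienkiewicz found lacunary sets with $p(\La)\ge\frac d{d-1}$ (see \cite{H1,CH}). Kesler, Lacey and Mena Arias \cite{KLM} showed that $p(\La)\le\frac{d-2}{d-3}$ for all lacunary $\La$; see also Cook and Hughes \cite{CH}. Recently Lee, Li, Liang and Shen \cite{LLLS} obtained endpoint estimates, and critical exponents for special families of sparse sets. The problem of computing $p(\La)$ from $\La$ is the subject of Hughes \cite{H2}, who proposed a conjectural answer.

We solve this problem for $d\ge6$ and all \emph{thin} sets, meaning those for which
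\[
\#(\La\cap[1,X])\le C(\log X)^C,\qquad X\ge2,
\]
with some constant $C$. Every lacunary set is thin, and so is $\{2^a3^b:a,b\ge0\}$.

\subsubsection*{Two notions of dimension}
The first is Euclidean. Let $N_\infty(R,\delta)$ be the least number of intervals of length $\delta R$ which cover $\{\sqrt\la:\la\in\La\}\cap[R,2R]$, and set
\[
\beta=\limsup_{\delta\to0}\frac{\log\sup_{R>0}N_\infty(R,\delta)}{\log(1/\delta)}\in[0,1].
\]
For lacunary sets $\beta=0$. Let $\sigma_\la$ be normalized surface measure on the Euclidean sphere of radius $\sqrt\la$. By \cite{SWW},
\begin{equation}\label{eq:SWW}
\Big\|\sup_{\la\in\La}|\sigma_\la*g|\Big\|_{L^p(\R^d)}\lesssim\|g\|_{L^p(\R^d)}\qquad\text{if }(d-1)(p-1)>\beta.
\end{equation}

The second is modelled on a quantity of Beltran, Roos and Seeger \cite{BRS}, later named the Legendre--Assouad function \cite{BRRS}. To describe the circular maximal operator with dilations in $E\subset[1,2]$ on radial functions, they replace the covering number $N(E,\delta)$ by $\sup_J|J|^{-\alpha}N(E\cap J,\delta)$. The interval $J$ is a second scale, at the disposal of the test function, and $\alpha$ depends on the Lebesgue exponent. In our setting intervals become residue classes, and the second scale is the number of moduli which a test function uses simultaneously.

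Let $N(\La,q)$ be the number of residue classes modulo $q$ that meet $\La$. Throughout, $Q\ge2$ is a power of two. Distinct prime powers in $[Q,2Q)$ are coprime, and for a nonempty set $\bq=\{q_1,\dots,q_k\}$ of them we write $N(\La,\bq)=N(\La,q_1\cdots q_k)$. For $\alpha\ge0$ define
\begin{equation}\label{eq:nu}
\Gamma_\alpha(Q)=\max_{\bq}\,(\#\bq)^\alpha\,N(\La,\bq)^{1/\#\bq},\qquad
\nu^\sharp(\alpha)=\limsup_{Q\to\infty}\frac{\log\Gamma_\alpha(Q)}{\log Q}.
\end{equation}
The equation $\nu^\sharp(\alpha)=(d-1)\alpha$ has exactly one solution $\alpha_\La\ge0$ (Lemma \ref{lem:nu}).

\begin{thm}\label{thm:main}
Let $d\ge6$ and let $\La\subset\N$ be thin. Then
\[
p(\La)=1+\max\big\{\tfrac{\beta}{d-1},\,\alpha_\La\big\}.
\]
That is, $M_\La$ is bounded on $\ell^p(\Z^d)$ if
\[
\max\{\beta,\nu^\sharp(p-1)\}<(d-1)(p-1),
\]
and unbounded if the opposite strict inequality holds.
\end{thm}

A single modulus only detects the number
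\[
\gamma=\limsup_{q\to\infty}\frac{\log N(\La,q)}{\log q}\qquad(q\text{ a prime power}).
\]
It decides whether the Euclidean range $p>1$ persists, but it does not determine $p(\La)$.

\begin{cor}\label{cor:lac}
Let $d\ge6$.
\begin{enumerate}[(i)]
\item For lacunary $\La$ we have $1+\frac\gamma{d-1}\le p(\La)\le1+\frac\gamma{d-2}$. In particular, $M_\La$ is bounded on $\ell^p$ for all $p>1$ if and only if $\gamma=0$.
\item For all $\gamma,\kappa\in[0,1]$ there is a lacunary set with $\nu^\sharp(\alpha)=\max\{\alpha,\gamma+\kappa\alpha\}$. It has this value of $\gamma$, and $p(\La)=1+\frac{\gamma}{d-1-\kappa}$.
\end{enumerate}
\end{cor}

The conjectures in \cite{CH,H2} predict $p(\La)\le\frac d{d-1}$ for lacunary sets. The examples with $\gamma=1$, $\kappa>0$ show that they need the correction supplied by $\nu^\sharp$.

\begin{remarka}
For $d=5$ our proof gives the formula in Theorem \ref{thm:main} when its right-hand side is less than $6/5$, and otherwise only the lower bound. The inequality $p(\La)\ge1+\alpha_\La$ holds for every $\La\subset\N$, but we prove no upper bound for sets which are not thin. We do not treat the endpoint $p=p(\La)$.
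\end{remarka}

\subsubsection*{Outline of the argument}
As in \cite{BRS}, one parameter organizes both directions of the proof. For the lower bound we test on random functions concentrated near many centers modulo each $q\in\bq$. For the upper bound we first work modulo an integer $W$. The part of the kernel that involves one prime at a time is estimated by sorting according to the number $k$ of moduli that contribute, and this produces exactly $\Gamma_{p-1}$. Positivity then controls the interaction of different primes. To pass to $\Z^d$ we split the operator into an $\ell^2$ part and an $\ell^p$ part, as in \cite{KLM}. Large radii transfer from the finite model. For the remaining radii the residues modulo different primes are independent only in small groups, and we need a maximal inequality that survives this (Lemma \ref{lem:type}).

\subsubsection*{Notation}
The letter $\varpi$ denotes a prime, $\tau(q)$ is the number of divisors of $q$, $\Z_q=\Z/q\Z$ and $e(t)=e^{2\pi it}$. Finite groups carry normalized Haar measure. Implicit constants may depend on $d$, $\La$, the Lebesgue exponents and $\eps$. Let
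\[
c_q(n)=\sum_{a\in\Z_q^\times}e(an/q),\qquad \Sigma_{q,a}=\{y\in\Z_q^d:|y|^2\equiv a\}.
\]
Recall that $c_q$ is multiplicative in $q$ and that $\sum_{q\mid W}c_q(n)=W\one_{W\mid n}$. We use the classical estimates (see \cite{Gr}), valid for $d\ge5$,
\begin{equation}\label{eq:classical}
\#S_\la\sim\la^{\frac d2-1},\qquad\#\Sigma_{q,a}\sim q^{d-1},
\end{equation}
and the Gauss sum bound
\begin{equation}\label{eq:gauss}
\big|\E_{y\in\Z_q^d}\,e\big((a|y|^2+b\cdot y)/q\big)\big|\le(2/q)^{d/2},\qquad a\in\Z_q^\times,\ b\in\Z^d.
\end{equation}

\subsubsection*{Structure of the paper}
\begin{itemize}
\item In \S\ref{sec:nu} we examine $\nu^\sharp$ and derive Corollary \ref{cor:lac} from Theorem \ref{thm:main}.
\item \S\ref{sec:nec} contains the lower bounds for $p(\La)$.
\item \S\ref{sec:prod} collects inequalities on product spaces.
\item In \S\ref{sec:mod} we bound the maximal operator on $\Z_W^d$, uniformly in $W$.
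\item In \S\ref{sec:Zd} we pass to $\Z^d$ and finish the proof of Theorem \ref{thm:main}.
\end{itemize}

\section{Properties of \texorpdfstring{$\nu^\sharp$}{the dimension function}}\label{sec:nu}

\begin{lemma}\label{lem:nu}
For $\alpha,t\ge0$,
\[
\max\{\alpha,\gamma\}\le\nu^\sharp(\alpha)\le\alpha+\gamma,\qquad 0\le\nu^\sharp(\alpha+t)-\nu^\sharp(\alpha)\le t.
\]
Hence $(d-1)\alpha-\nu^\sharp(\alpha)$ is continuous and strictly increasing, and its zero $\alpha_\La$ lies in $[\frac\gamma{d-1},\frac\gamma{d-2}]$.
\end{lemma}

\begin{proof}
The upper bounds follow from $1\le\#\bq\le Q$ and
\begin{equation}\label{eq:submult}
N(\La,\bq)\le\prod_{q\in\bq}N(\La,q).
\end{equation}
For the lower bounds let $\bq$ be a single prime power, or the set of all primes in $[Q,2Q)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lac}, given Theorem \ref{thm:main}]
Part (i) follows from Lemma \ref{lem:nu}. For (ii), select $Q^{\kappa+o(1)}$ primes in each interval $[Q,2Q)$. Let $E_\varpi=\Z\cap[0,\varpi^\gamma)$ if $\varpi$ is selected, and $E_\varpi=\{0\}$ otherwise. Take a sequence of points $(a_{n,\varpi})_\varpi$ in $\prod_\varpi E_\varpi$ in which every pattern on finitely many primes occurs infinitely often. Choose $\la_n\ge2\la_{n-1}$ with
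\[
\la_n\equiv a_{n,\varpi}\pmod{\varpi^{2^n}}\qquad\text{for all }\varpi\le2^n,
\]
and let $\La=\{\la_n\}$. If $\bq$ consists of powers of $\varpi_1,\dots,\varpi_k$ in $[Q,2Q)$, then
\[
0\le N(\La,\bq)-\prod_{i=1}^k\#E_{\varpi_i}\lesssim\log Q.
\]
Taking for $\bq$ the selected primes in $[Q,2Q)$ gives $\nu^\sharp(\alpha)\ge\gamma+\kappa\alpha$. In general, let $m\le Q^{\kappa+o(1)}$ be the number of selected $\varpi_i$. Then $N(\La,\bq)^{1/k}\lesssim Q^{\gamma m/k}\log Q$. So $k^\alpha N(\La,\bq)^{1/k}$ is at most $Q^{\gamma+\kappa\alpha+o(1)}$ if $k\le m\log Q$, and at most $Q^{\alpha+o(1)}$ otherwise. Together with Lemma \ref{lem:nu} this determines $\nu^\sharp$, and hence $\alpha_\La$.
\end{proof}

\section{Necessary conditions}\label{sec:nec}

In this section $d\ge5$, $1<p\le2$, and $M_\La$ is assumed to be bounded on $\ell^p(\Z^d)$ with norm $A$. Truncating periodic functions to large cubes, first for finite subsets of $\La$, shows that $M_\La$ has norm at most $A$ on $L^p(\Z_W^d)$ for every $W$.

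The first lemma uses a single center. Part (i) is the obstruction behind Zienkiewicz's examples, and part (ii) is the one from \cite{SWW}.

\begin{lemma}\label{lem:onecenter}
\begin{enumerate}[(i)]
\item $N(\La,q)\lesssim q^{(d-1)(p-1)}$ for all $q$.
\item If $\La$ is thin, then $\beta\le(d-1)(p-1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use counting measure. If $f\ge0$ and $n$ of the functions $A_\la f$, $\la\in\La$, are supported in disjoint sets of size at most $V$, then H\"older's inequality gives
\[
A^p\|f\|_p^p\ge nV^{1-p}\|f\|_1^p.
\]
For (i) take the point mass at $0\in\Z_q^d$. The supports lie in the sets $\Sigma_{q,\la}$, so $n=N(\La,q)$ and $V\sim q^{d-1}$ are admissible.

For (ii), if $1/R\le\delta<1/2$, let $f$ be the indicator function of $\{|y|\le\delta R\}$. Using $3\delta R$-separated radii in $[R,2R]$ we may take $n\sim N_\infty(R,\delta)$ and $V\sim\delta R^d$. Thus $N_\infty(R,\delta)\lesssim\delta^{-(d-1)(p-1)}$. If $\delta<1/R$, then $N_\infty(R,\delta)\lesssim(\log\frac1\delta)^C$ because $\La$ is thin.
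\end{proof}

To use several moduli at once we have to choose one radius which suits many of them. Put $H=1+\log(2Q)$.

\begin{lemma}\label{lem:select}
Let $q_1,\dots,q_k<2Q$ and $N\ge1$. Let $B_i\subset\Z_{q_i}$ be random sets for which the events $\{a\in B_i\}$ are independent and have probability at least $c_0/N$. With $c_1=1-e^{-c_0}$, every nonempty $\mathcal C\subset\prod_i\Z_{q_i}$ satisfies
\[
\E\max_{(a_i)\in\mathcal C}\#\{i:a_i\in B_i\}\ge\frac{c_1}H\log\frac{\#\mathcal C}{(NH)^k}.
\]
\end{lemma}

\begin{proof}
We induct on $k$, the case $k=0$ being trivial. Order the fibers of $\mathcal C$ over the first coordinate by decreasing size. Since $\sum_{b\le q_1}1/b\le H$, there is $b$ such that the $b$-th fiber has at least $\#\mathcal C/(bH)$ elements. If $b\le N$, apply the induction hypothesis to the largest fiber.

If $b>N$, then with probability at least $c_1$ one of the first $b$ fibers lies over a point of $B_1$. Choose such a fiber if possible, and the first fiber otherwise. The chosen fiber has at least $\#\mathcal C/(2QH)$ elements and is independent of $B_2,\dots,B_k$. The induction hypothesis for it falls short of the claimed bound by at most $c_1H^{-1}\log(2Q/N)\le c_1$, and the first coordinate makes up the difference.
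\end{proof}

\begin{proposition}\label{prop:nec}
For large $Q$ we have $\Gamma_{p-1}(Q)\lesssim(\log Q)^4Q^{(d-1)(p-1)}$. In particular $p\ge1+\alpha_\La$.
\end{proposition}

\begin{proof}
Fix $\bq$, and let $k=\#\bq$ and $N=N(\La,\bq)^{1/k}/(eH)$. If $N<H^2$, the required bound for $\bq$ follows from $k\le Q$. Otherwise define $h\ge1$ by $h^{p-1}=N/H^2$. By \eqref{eq:submult} and Lemma \ref{lem:onecenter}(i), $h\le Q^{d-1}$ for large $Q$.

For $q\in\bq$ let $Y_q\subset\Z_q^d$ be a random set, all points being chosen independently with probability $\theta=Q^{1-d}/N$. Put
\[
f(y)=\prod_{q\in\bq}\big(1+h\one_{Y_q}(y)\big).
\]
Then
\begin{equation}\label{eq:fnorm}
\E\|f\|_p^p\le\exp(4k\theta h^p)=\exp\big(4khQ^{1-d}H^{-2}\big).
\end{equation}

Fix $x$, and let $K_{q,a}=\#(Y_q\cap(x-\Sigma_{q,a}))$ and $B_q=\{a\in\Z_q:K_{q,a}\ge1\}$. By \eqref{eq:classical} these sets satisfy the hypothesis of Lemma \ref{lem:select}. So we can choose $\la\in\La$, as a function of the numbers $K_{q,a}$, such that
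\[
Z=\#\{q\in\bq:\la\bmod q\in B_q\}\quad\text{satisfies}\quad\E Z\gtrsim k/H.
\]
Condition on all $K_{q,a}$. The sets $Y_q$ remain independent, and for every $y\in S_\la$ the point $x-y$ belongs to $Y_q$ with probability $K_{q,\la}/\#\Sigma_{q,\la}$. The conditional expectation of $A_\la f(x)$ is therefore at least $(1+chQ^{1-d})^Z$. Jensen's inequality and $h\le Q^{d-1}$ give
\[
\E\,M_\La f(x)\ge\exp\big(c'khQ^{1-d}H^{-1}\big).
\]
This holds for every $x$, while $\E\|M_\La f\|_1\le A(\E\|f\|_p^p)^{1/p}$. Comparing with \eqref{eq:fnorm} we find $kh\lesssim HQ^{d-1}$ for large $Q$. Consequently
\[
k^{p-1}N(\La,\bq)^{1/k}=eH^3(kh)^{p-1}\lesssim H^4Q^{(d-1)(p-1)}.\qedhere
\]
\end{proof}

\section{Inequalities on product spaces}\label{sec:prod}

Let $\Omega=\prod_i\Omega_i$ be a finite product of finite probability spaces. For a set $I$ of indices, $z_I$ denotes the corresponding variables, $\E_I$ is integration in $z_I$, and $\Delta_I=\prod_{i\in I}(1-\E_i)$. Let $\cV_I$ be the space of functions of $z_I$ with mean zero in each of these variables. The spaces $\cV_I$ are mutually orthogonal. We use the mixed norms
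\[
\|u\|_{p,J}=\big(\E_J(\E_{J^c}|u|^2)^{p/2}\big)^{1/p}.
\]

Fix $D\ge1$ and a family $\cI$ of index sets of size at most $D$, closed under taking subsets. Below $I$ and $J$ range over $\cI$. Let $\Pi$ be the orthogonal projection onto $\cV=\bigoplus_I\cV_I$. A probability measure $\mu$ on $\Omega$ is \emph{$s$-uniform} if its marginal on the union of any $s$ members of $\cI$ is the given product measure. In this section the constants $C$ depend only on the exponents $p$ and $s$.

We begin with a version of Rosenthal's inequality \cite{Ro} in several indices (compare \cite{GLZ}). The proof is the tensorization argument used by Keller, Lifshitz and Marcus \cite{KLMa}.

\begin{lemma}\label{lem:ros}
Let $s\ge2$. For $h\in\cV$,
\begin{equation}\label{eq:ros}
\|h\|_s^s\le C^D\sum_J\|\Delta_Jh\|_{s,J}^s.
\end{equation}
If each $g_I$ is a function of $z_I$, then
\begin{equation}\label{eq:ros2}
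\Big\|\sum_I\Delta_Ig_I\Big\|_s^s\le C^D\sum_J\E\Big(\sum_{I\supset J}\E_{I\setminus J}|g_I|^2\Big)^{s/2}.
\end{equation}
\end{lemma}

\begin{proof}
In any Hilbert space,
\[
|a+b|^s\le|a|^s+s|a|^{s-2}\mathrm{Re}\langle a,b\rangle+C(|a|^{s-2}|b|^2+|b|^s).
\]
Hence there is $\eta=\eta(s)\in(0,1)$ such that $T_i=\E_i+\eta(1-\E_i)$ satisfies
\[
\E_i|T_iv|^s\le(\E_i|v|^2)^{s/2}+\E_i|(1-\E_i)v|^s
\]
for Hilbert space valued $v$. By induction on the number of variables, $\|(\prod_iT_i)v\|_s^s$ is at most the sum of $\|\Delta_Jv\|_{s,J}^s$ over all index sets $J$. In the inductive step, the first term on the right is treated by regarding $v$ as a function of the other variables with values in an $L^2(\Omega_i)$ space. For $h=\sum_Ih_I$ with $h_I\in\cV_I$, take $v=\sum_I\eta^{-\#I}h_I$. For fixed $z_J$ the functions $h_I$, $I\supset J$, are orthogonal in the other variables, and \eqref{eq:ros} follows.

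For $h=\sum_I\Delta_Ig_I$ we have $\Delta_Jh=\Delta_J\sum_{I\supset J}\Delta_{I\setminus J}g_I$. The operator $\Delta_J$ has norm at most $2^D$ for $\|\cdot\|_{s,J}$, and the summands are orthogonal in $z_{J^c}$. This gives \eqref{eq:ros2}.
\end{proof}

Part (i) of the next lemma is a local form of an estimate of Ionescu and Wainger \cite{IW}; see also \cite{Tao}.

\begin{lemma}\label{lem:proj}
Let $1<p\le2$.
\begin{enumerate}[(i)]
\item If $s\ge p'$ is even and $\mu$ is $s$-uniform, then $\|\Pi g\|_{L^{p'}(\mu)}\le C^D\|g\|_{p'}$.
\item For every $u$ there are $u^J\in\Delta_J\cV$, depending continuously on $u$, with
\[
\Pi u=\sum_Ju^J,\qquad\sum_J\|u^J\|_{p,J}^p\le C^D\|u\|_p^p.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The operator $\Delta_J\Pi$ is the tensor product of $\Delta_J$ with an orthogonal projection in the variables $z_{J^c}$. So it has norm at most $2^D$ for each of the norms $\|\cdot\|_{r,J}$. This gives the case $r=\infty$ of
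\[
\Big(\sum_J\|\Delta_J\Pi g\|_{r,J}^r\Big)^{1/r}\le2^D\|g\|_r,\qquad 2\le r\le\infty.
\]
The case $r=2$ holds because each $I$ has at most $2^D$ subsets, and the others follow by interpolation. By \eqref{eq:ros}, $\|\Pi g\|_s\le C^D\|g\|_s$. Expanding the even power shows $\|\Pi g\|_{L^s(\mu)}=\|\Pi g\|_s$, and likewise with $2$ in place of $s$. Interpolation proves (i).

By \eqref{eq:ros}, for $g\in\cV$,
\[
|\langle u,g\rangle|\le C^D\|u\|_p\Big(\sum_J\|\Delta_Jg\|_{p',J}^{p'}\Big)^{1/p'}.
\]
The Hahn--Banach theorem yields $v^J$ with $\sum_J\|v^J\|_{p,J}^p\le C^D\|u\|_p^p$ and $\langle u,g\rangle=\sum_J\langle v^J,\Delta_Jg\rangle$ for $g\in\cV$. Take $u^J=\Delta_J\Pi v^J$. Finally, the decomposition that minimizes $\sum_J\|u^J\|_{p,J}^p$ is unique by strict convexity. As the dimension is finite, it is continuous in $u$.
\end{proof}

For independent summands the following estimate is a variant of Nemirovski's inequality (see \cite{DGVW}). We need it for overlapping sets $I$ and under limited independence.

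\begin{lemma}\label{lem:type}
Let $1<p<2$, let $s\ge2$ be even and let $\mu$ be $(s+1)$-uniform. If $h_{I,\la}\in\cV_I$, where $\la$ ranges over a set with $n$ elements, then
\[
\Big\|\max_\la\Big|\sum_Ih_{I,\la}\Big|\Big\|_{L^p(\mu)}\le C^Dn^{1/s}\Big(\sum_I\big\|\max_\la|h_{I,\la}|\big\|_p^p\Big)^{1/p}.
\]
\end{lemma}

\begin{proof}
For arbitrary functions $h_{I,\la}$ of $z_I$ define
\[
Th=\max_\la\Big|\sum_I\Delta_Ih_{I,\la}\Big|,\qquad H_I=\max_\la|h_{I,\la}|.
\]
Clearly $\|Th\|_{L^1(\mu)}\le2^D\sum_I\|H_I\|_1$. By homogeneity and the Marcinkiewicz interpolation theorem it suffices to prove
\begin{equation}\label{eq:weak2}
\mu\{Th>2n^{1/s}\}\le C^DV,\qquad V=\sum_I\|H_I\|_2^2.
\end{equation}
Let $V_J=\sum_{I\supset J}\E_{I\setminus J}H_I^2$, a function of $z_J$. Then
\begin{equation}\label{eq:VJ}
\sum_J\E V_J\le2^DV,\qquad\sum_{J'\supset J}\E_{J'\setminus J}V_{J'}\le2^DV_J.
\end{equation}
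Fix an ordering of $\cI$ and split $h_{I,\la}=g_{I,\la}+\sum_{J\subset I}b^J_{I,\la}$. Here $g_{I,\la}$ is the restriction of $h_{I,\la}$ to the set where $\max_{J\subset I}V_J\le1$. The function $b^J_{I,\la}$ is the restriction to the set where this maximum exceeds $1$ and is first attained at $J$.

We have $\sum_{I\supset J}\E_{I\setminus J}|g_{I,\la}|^2\le V_J\one_{\{V_J\le1\}}$. By $s$-uniformity, \eqref{eq:ros2} and \eqref{eq:VJ},
\[
\int\Big|\sum_I\Delta_Ig_{I,\la}\Big|^sd\mu\le C^DV.
\]
Summing over $\la$ gives $\mu\{Tg>n^{1/s}\}\le C^DV$.

The remaining terms contribute $\sum_J\Delta_JF^J_\la$, where $F^J_\la=\sum_{I\supset J}\Delta_{I\setminus J}b^J_{I,\la}$. This function vanishes unless $V_J>1$. For $J'\supset J$,
\[
\sum_{I\supset J'}\E_{I\setminus J'}|b^J_{I,\la}|^2\le V_{J'}\one_{\{V_{J'}\le V_J\}}.
\]
Fix $z_J$ and apply \eqref{eq:ros2} in the other variables. With \eqref{eq:VJ} we obtain $\E_{J^c}|F^J_\la|^s\le C^DV_J^{s/2}$. Let $\mu'$ be any $(s+1)$-uniform measure. Given $z_J$, it assigns the same value to the $s$-th moment of $F^J_\la$. Bounding the maximum by an $\ell^s$ sum, we get
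\[
\int\max_\la|F^J_\la|\,d\mu'\le C^Dn^{1/s}\,\E\big[V_J^{1/2}\one_{\{V_J>1\}}\big]\le C^Dn^{1/s}\,\E V_J.
\]
Now $\Delta_J$ is a signed sum of at most $2^D$ operators $\E_{J''}$, and resampling the variables $z_{J''}$ turns $\mu$ into another $(s+1)$-uniform measure. Therefore
\[
\int\max_\la\Big|\sum_J\Delta_JF^J_\la\Big|\,d\mu\le C^Dn^{1/s}V,
\]
and Markov's inequality completes the proof of \eqref{eq:weak2}.
\end{proof}

\section{Estimates modulo \texorpdfstring{$W$}{W}}\label{sec:mod}

In this section $d\ge5$, the set $\La$ is arbitrary, and
\begin{equation}\label{eq:hyp}
1+\alpha_\La<p<p_*:=\frac{2(d-2)}d.
\end{equation}
By Lemma \ref{lem:nu} there is $c>0$ such that
\begin{equation}\label{eq:Gamma}
\Gamma_{p-1}(Q)\lesssim Q^{(d-1)(p-1)-c}.
\end{equation}
Taking $\#\bq=1$ and multiplying over the prime powers in $q$, we get for all $q\in\N$
\begin{equation}\label{eq:single}
N(\La,q)\lesssim q^{(d-1)(p-1)+\eps}.
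\end{equation}
Let $C_{q,\la}$ be convolution with $c_q(|y|^2-\la)$ on $\Z_q^d$, or on $\Z_W^d$ for a multiple $W$ of $q$. It depends only on $\la\bmod q$, and $C_{qq',\la}=C_{q,\la}\otimes C_{q',\la}$ for coprime $q,q'$.

\subsection{One modulus}
The second estimate below is uniform in $\la$, although the sphere degenerates to a cone when $q\mid\la$. Its proof adapts the density decomposition of Heo, Nazarov and Seeger \cite{HNS}, and is the only place where $p<p_*$ is needed rather than $p<2$.

\begin{lemma}\label{lem:one}
For all $q\in\N$ and $1<p<p_*$,
\begin{align}
\big\|\sup_{\la\in\N}|C_{q,\la}v|\big\|_2&\lesssim q^{1-\frac d2}\|v\|_2,\label{eq:L2}\\
\sup_{\la\in\N}\|C_{q,\la}v\|_p&\lesssim q^{-\frac{d-1}{p'}+\eps}\|v\|_p.\label{eq:Lp}
\end{align}
\end{lemma}

\begin{proof}
Let $U_a$ be convolution with $e(a|y|^2/q)$, so that $C_{q,\la}=\sum_{a\in\Z_q^\times}e(-a\la/q)U_a$. By \eqref{eq:gauss}, $\|U_a\|_{2\to2}\lesssim q^{-d/2}$, which proves \eqref{eq:L2}.

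For \eqref{eq:Lp} we may assume $q=\varpi^j$, by taking tensor products. Then $c_q(n)=q\one_{q\mid n}-(q/\varpi)\one_{(q/\varpi)\mid n}$, so $C_{q,\la}$ is bounded on $L^1$ by \eqref{eq:classical}. By interpolation it suffices to prove restricted weak type $(p_*,p_*)$ with constant $O(\tau(q)q^{-(d-1)/p_*'})$. This follows from
\begin{equation}\label{eq:rwt}
\#\big\{|C_{q,\la}\one_F|>q^{1-d}G^{d/4}\big\}\lesssim\tau(q)\,q^{d-1}G^{1-\frac d2}\,\#F
\end{equation}
for all $F\subset\Z_q^d$ and $G>0$. For $G\le1$ this is a consequence of the $L^1$ bound, so let $G>1$.

For a divisor $g>G$ of $q$, call a residue class modulo $q/g$ heavy if it contains more than $Gg^{d/2-1}$ points of $F$. Since $\varpi\mid g$, the operator $C_{q,\la}$ maps functions supported in such a class to functions supported in a translate of $\{|y|^2\equiv\la\bmod q/g\}$. This set has $O(q^{d-1}g)$ points. The union of these sets over all heavy classes has size
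\[
\lesssim\sum_{g\mid q,\ g>G}q^{d-1}G^{-1}g^{2-\frac d2}\,\#F\le\tau(q)q^{d-1}G^{1-\frac d2}\,\#F.
\]
So we may remove the heavy classes from $F$.

Let $a,a'\in\Z_q^\times$, and let $g$ be the reduced denominator of $(a-a')/q$. For each $g$ there are at most $qg$ such pairs. With respect to counting measure, $U_{a'}^*U_a$ has a convolution kernel of modulus
\[
q^{-d}\,\big|\E_y\,e\big(((a-a')|y|^2+2a\,y\cdot z)/q\big)\big|.
\]
This vanishes unless $2z\equiv0\bmod q/g$, and it is $O(q^{-d}g^{-d/2})$ by \eqref{eq:gauss}. We use this bound for $g>G$, and $\|U_{a'}^*U_a\|_{2\to2}\lesssim q^{-d}$ for $g\le G$. As no class is heavy,
\[
\sum_x|C_{q,\la}\one_F(x)|^2\lesssim q^{1-d}\,\#F\Big(\sum_{g\mid q,\ g\le G}g+\sum_{g\mid q,\ g>G}G\Big)\le\tau(q)q^{1-d}G\,\#F.
\]
Chebyshev's inequality gives \eqref{eq:rwt}.
\end{proof}

\subsection{One prime at a time}
The next lemma is where $\Gamma_{p-1}$ enters the upper bound.

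\begin{lemma}\label{lem:union}
For each prime power $q\in[Q,2Q)$ and $a\in\Z_q$ let $h_{q,a}\ge0$ be a function on $\Z_q^d$ with $\|h_{q,a}\|_p\le\eta_q$. Then, on $\prod_q\Z_q^d$,
\[
\Big\|\sup_{\la\in\La}\sum_qh_{q,\la}\Big\|_p^p\lesssim(\log Q)^{p+1}\,\Gamma_{p-1}(Q)\sum_q\eta_q^p.
\]
\end{lemma}

\begin{proof}
Normalize $\sum_q\eta_q^p=1$. Write $\Gamma=\Gamma_{p-1}(Q)$, and let $\Phi$ be the supremum on the left. Suppose $\Phi>Ht$, with $H=1+\log(2Q)$. Ordering the summands by size, we find $\la\in\La$, $k\ge1$ and a set $\bq$ of $k$ moduli with $h_{q,\la}>t/k$ for all $q\in\bq$. For fixed $\bq$ there are $N(\La,\bq)\le(\Gamma k^{1-p})^k$ relevant classes of $\la$. For each of them the $k$ events are independent. Hence
\[
\mathbb P(\Phi>Ht)\le\sum_{k\ge1}(\Gamma k^{1-p})^k\sum_{\#\bq=k}\prod_{q\in\bq}\Big(\frac{k\eta_q}t\Big)^p
\le\sum_{k\ge1}\frac{(\Gamma kt^{-p})^k}{k!}\le\sum_{k\ge1}(e\Gamma t^{-p})^k.
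\]
It follows that $\mathbb P(\Phi>Ht)\lesssim\Gamma t^{-p}$ for all $t>0$. Since $\Phi\le(2Q)^{d+1}$, integration in $t$ costs only a factor $\log Q$.
\end{proof}

Fix $W=\prod_\varpi\varpi^{e_\varpi}$. For a set $B$ of primes dividing $W$ let $\Omega_B=\prod_{\varpi\in B}\Z_{\varpi^{e_\varpi}}^d$. Define
\[
\chi_{\varpi,\la}(y)=\sum_{j=1}^{e_\varpi}c_{\varpi^j}(|y|^2-\la),
\]
and note that $1+\chi_{\varpi,\la}\ge0$. Let $T_{B,\la}$ and $L_{B,\la}$ be the convolution operators on $\Omega_B$ with kernels $\prod_{\varpi\in B}(1+\chi_{\varpi,\la})$ and $\sum_{\varpi\in B}\chi_{\varpi,\la}$, respectively.

\begin{lemma}\label{lem:linear}
There is $c>0$ such that, if $B\subset[P,2P)$ and $P\ge2$ is a power of two, then uniformly in $W$
\[
\big\|\sup_{\la\in\La}|L_{B,\la}u|\big\|_p\lesssim P^{-c}\|u\|_p.
\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:proj}(ii) on $\Omega_B$, with $\cI$ the sets of size at most one. We obtain $u^\emptyset$, and functions $u^\varpi$ of the single variable $z_\varpi$, such that
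\[
\|u^\emptyset\|_2^p+\sum_\varpi\|u^\varpi\|_p^p\lesssim\|u\|_p^p,\qquad C_{\varpi^j,\la}u=C_{\varpi^j,\la}(u^\emptyset+u^\varpi).
\]
By \eqref{eq:L2} the contribution of $u^\emptyset$ has norm $\lesssim\sum_{q\ge P}q^{1-d/2}\|u\|_p\lesssim P^{-1/2}\|u\|_p$. Group the other terms according to the interval $[Q,2Q)$ which contains $q=\varpi^j$, and apply Lemma \ref{lem:union} with $h_{q,a}=|C_{q,a}u^\varpi|$. By \eqref{eq:Lp} and \eqref{eq:Gamma} each group has norm
\[
\lesssim Q^{2\eps}\,\Gamma_{p-1}(Q)^{1/p}\,Q^{-(d-1)/p'}\|u\|_p\lesssim Q^{2\eps-c/p}\|u\|_p.
\]
Take $\eps$ small and sum over $Q\ge P$.
\end{proof}

\subsection{All primes}

\begin{proposition}\label{prop:modW}
Under \eqref{eq:hyp}, uniformly in $W$,
\[
\Big\|\sup_{\la\in\La}\Big|\sum_{q\mid W}C_{q,\la}u\Big|\Big\|_{L^p(\Z_W^d)}\lesssim\|u\|_{L^p(\Z_W^d)}.
\]
\end{proposition}

\begin{proof}
Let $\mathfrak m(B)$ be the $L^p(\Omega_B)$ norm of $u\mapsto\sup_{\la\in\La}|T_{B,\la}u|$. We have to bound it when $B$ is the set of all prime factors of $W$. Let $B'$ and $B''$ be disjoint, and let $U_\la$ be any linear operators on $\Omega_{B''}$. Since $T_{B',\la}$ is positive,
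\[
|(T_{B',\la}\otimes U_\la)u|\le T_{B',\la}\big(\sup_{\la'\in\La}|U_{\la'}u|\big).
\]
By Fubini's theorem,
\begin{equation}\label{eq:tensor}
\big\|\sup_{\la\in\La}|(T_{B',\la}\otimes U_\la)u|\big\|_p\le\mathfrak m(B')\,\big\|\sup_{\la\in\La}|U_\la u|\big\|_p.
\end{equation}
In particular $\mathfrak m(B'\cup B'')\le\mathfrak m(B')\mathfrak m(B'')$.

Now let $B\subset[P,2P)$ and $n=\#B$. Multiply in the factors $1+\chi_{\varpi,\la}$ one at a time, and average over all orderings of $B$. The resulting telescoping sum is
\[
T_{B,\la}=\E_B+\sum_{m=0}^{n-1}\frac1{n-m}\binom nm^{-1}\sum_{\substack{B'\subset B\\ \#B'=m}}T_{B',\la}\otimes L_{B\setminus B',\la}.
\]
Let $\mathfrak m_P$ be the maximum of $\mathfrak m(B)$ over all sets $B\subset[P,2P)$ of prime factors of $W$. It is finite. Lemma \ref{lem:linear} and \eqref{eq:tensor} give
\[
\mathfrak m_P\le1+CP^{-c}(\log P)\,\mathfrak m_P.
\]
Thus $\mathfrak m_P\le1+P^{-c/2}$ for $P\ge P_0$, with $P_0$ independent of $W$. For each of the finitely many primes $\varpi<P_0$, Lemma \ref{lem:linear} gives $\mathfrak m(\{\varpi\})\lesssim1$. Since $\prod_P(1+P^{-c/2})$ converges, submultiplicativity finishes the proof.
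\end{proof}

\section{Estimates on \texorpdfstring{$\Z^d$}{the lattice}}\label{sec:Zd}

From now on $\La$ is thin, and $p$ satisfies \eqref{eq:hyp} and $(d-1)(p-1)>\beta$.

\subsection{Approximation and sampling}
We recall the decomposition of Magyar, Stein and Wainger \cite[Propositions 3.1 and 4.1]{MSW}, written in terms of kernels. Let $\phi$ be a Schwartz function with $\widehat\phi$ supported in $[-\frac14,\frac14]^d$ and equal to $1$ on $[-\frac18,\frac18]^d$. Put $\phi_\rho=\rho^{-d}\phi(\cdot/\rho)$. For a constant $a_d>0$ we have on $\Z^d$
\[
k_\la:=a_d\la^{1-\frac d2}\one_{S_\la}=\sum_{q\ge1}K_\la^q+E_\la,\qquad K^q_\la(y)=c_q(|y|^2-\la)\,(\sigma_\la*\phi_q)(y),
\]
where
\begin{equation}\label{eq:MSW}
\big\|\sup_\la|K^q_\la*f|\big\|_2\lesssim q^{1-\frac d2}\|f\|_2,\qquad
\big\|\sup_{R\le\sqrt\la\le2R}|E_\la*f|\big\|_2\lesssim R^{2-\frac d2}\|f\|_2.
\end{equation}
By \eqref{eq:classical}, $A_\la f\sim k_\la*f$ for $f\ge0$.

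Let $L\ge2$ be an integer and let $\{1,\dots,L\}\subset\cQ\subset\N\cap[1,\rho]$. Define
\begin{equation}\label{eq:model}
B_\la(y)=b_\la(y)\,(\phi_\rho*\sigma_\la*\phi_\rho)(y),\qquad b_\la(y)=\sum_{q\in\cQ}c_q(|y|^2-\la).
\end{equation}

\begin{lemma}\label{lem:approx}
We have
\[
\Big\|\sup_{\la\in\La,\ \la\ge\rho^4}|(k_\la-B_\la)*f|\Big\|_2\lesssim L^{-1/2}\|f\|_2.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:MSW}, the terms $E_\la$ and $K^q_\la$ with $q\notin\cQ$ contribute $O(L^{2-d/2})$. For $q\in\cQ$, the difference between $K_\la^q$ and the corresponding term of $B_\la$ has multiplier
\[
\sum_{a\in\Z_q^\times}e(-a\la/q)\sum_{b\in\Z^d}G(a,q,b)\,m(\xi-b/q),\qquad
m(\eta)=\widehat{\sigma_\la}(\eta)\big(\widehat\phi(q\eta)-\widehat\phi(\rho\eta)^2\big),
\]
where $G(a,q,b)$ is a Gauss sum as in \eqref{eq:gauss}. The translates of $m$ have disjoint supports, and $m(\eta)=0$ for $|\eta|\le1/(8\rho)$. So the multiplier is
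\[
O\big(q^{1-d/2}(\rho/\sqrt\la)^{(d-1)/2}\big)=O(q^{1-d/2}\la^{-1/2}).
\]
Sum over $q$, and then over $\la$. Since $\La$ is thin, the total is $O(\rho^{-1})$.
\end{proof}

To estimate $B_\la$ on $\ell^p$ we separate the arithmetic and Euclidean variables. Let $\Psi=c\,(1+|\cdot|)^{-d-1}*|\phi|^2$, with $c$ chosen so that $\int\Psi=1$. Then $|\phi|\lesssim\Psi$, and $\widehat\Psi$ is supported in $[-\frac12,\frac12]^d$. For $\zeta\in\R^d$ put
\[
\mu_\zeta=\sum_{x\in\Z^d}\rho^{-d}\Psi\big((x-\zeta)/\rho\big)\,\delta_x.
\]
By Poisson summation, $\mu_\zeta$ is a probability measure on $\Z^d$ which is uniformly distributed modulo every $q\le\rho$.

Let $\Omega$ be a finite quotient of $\Z^d$, and let $\Pi$ be a translation invariant orthogonal projection on $L^2(\Omega)$, with convolution kernel $\pi$. Let $b_\la$ now be any functions in the range of $\Pi$, and define $B_\la$ by the first formula in \eqref{eq:model}. For finitely supported $f$ set
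\[
u(z,\zeta)=\sum_{y\in\Z^d}\pi(z-y)\,\phi_\rho(\zeta-y)f(y),\qquad(z,\zeta)\in\Omega\times\R^d.
\]
Below, $\sigma_\la*$ acts in $\zeta$ and $b_\la*$ acts in $z$.

\begin{lemma}\label{lem:sample}
For every $\La'\subset\La$,
\begin{equation}\label{eq:out}
\big\|\sup_{\la\in\La'}|B_\la*f|\big\|_{\ell^p}^p\lesssim\iint\sup_{\la\in\La'}|\sigma_\la*b_\la*u(z,\zeta)|^p\,d\mu_\zeta(z)\,d\zeta.
\end{equation}
If $\|\Pi g\|_{L^{p'}(\mu_\zeta)}\le A\|g\|_{L^{p'}(\Omega)}$ for all $g$ and $\zeta$, then
\begin{equation}\label{eq:in}
\|u\|_{L^p(\Omega\times\R^d)}\lesssim A\|f\|_{\ell^p}.
\end{equation}
\end{lemma}

\begin{proof}
Since $b_\la*\pi=b_\la$, we have
\[
B_\la*f(x)=\int\phi_\rho(x-\zeta)\,(\sigma_\la*b_\la*u)(x,\zeta)\,d\zeta.
\]
Apply H\"older's inequality and sum in $x$ to get \eqref{eq:out}. For $g\in L^{p'}(\Omega)$,
\[
|\langle u(\cdot,\zeta),g\rangle|\lesssim\int|f|\,|\Pi g|\,d\mu_\zeta\le A\|f\|_{L^p(\mu_\zeta)}\|g\|_{p'}.
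\]
As $\int\|f\|_{L^p(\mu_\zeta)}^p\,d\zeta=\|f\|_{\ell^p}^p$, this gives \eqref{eq:in}.
\end{proof}

\subsection{Large radii}

\begin{proposition}\label{prop:large}
Let $\cQ$ be the set of divisors of $W$ and let $\rho\ge W$. Then the kernels \eqref{eq:model} satisfy $\|\sup_{\la\in\La}|B_\la*f|\|_p\lesssim\|f\|_p$, uniformly in $W$ and $\rho$.
\end{proposition}

\begin{proof}
Use Lemma \ref{lem:sample} with $\Omega=\Z_W^d$ and $\Pi$ the identity. Every $\mu_\zeta$ induces Haar measure on $\Omega$, so $A=1$. Moreover
\[
|\sigma_\la*b_\la*u|\le\sigma_\la*\sup_{\la'\in\La}|b_{\la'}*u|.
\]
Apply \eqref{eq:SWW} for fixed $z$, then Proposition \ref{prop:modW} for fixed $\zeta$, and finally \eqref{eq:in}.
\end{proof}

\subsection{Intermediate radii}

\begin{proposition}\label{prop:inter}
Let $s\ge p'$ be even, $\cQ=\{1,\dots,L\}$ and $\rho=L^{s+2}$. For every finite $\La'\subset\La$, the kernels \eqref{eq:model} satisfy
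\[
\big\|\max_{\la\in\La'}|B_\la*f|\big\|_p\lesssim_{s,\eps}L^\eps(\#\La')^{1/s}\|f\|_p.
\]
\end{proposition}

\begin{proof}
We first arrange that each prime occurs with only one exponent. For $\varpi\le L$ choose independent random integers $e_\varpi\ge1$, with $\mathbb P(e_\varpi=j)$ proportional to $j^{-2}$. For a set $I$ of primes let $q_I=\prod_{\varpi\in I}\varpi^{e_\varpi}$, and let $\cI=\{I:q_I\le L\}$. A given $q\le L$ is of the form $q_I$ with probability at least $\tau(q)^{-3}\gtrsim L^{-\eps}$. Hence $\sum_{q\le L}c_q$ is an average of sums $\sum_{I\in\cI}w_Ic_{q_I}$ with $0\le w_I\lesssim L^\eps$. It suffices to fix the exponents and to treat
\[
b_\la(y)=\sum_{I\in\cI}w_I\,c_{q_I}(|y|^2-\la).
\]

We are now in the setting of \S\ref{sec:prod}, with $\Omega=\prod_{\varpi\le L}\Z^d_{\varpi^{e_\varpi}}$ and $D=o(\log L)$. All factors $C^D$ are therefore $O_{s,\eps}(L^\eps)$. The functions $b_\la$ belong to $\cV$, and the measures $\mu_\zeta$ are $(s+2)$-uniform. Lemma \ref{lem:proj}(i) and \eqref{eq:in} give $\|u\|_p\lesssim L^\eps\|f\|_p$. Applying Lemma \ref{lem:proj}(ii) for each $\zeta$, we write $u=\Pi u=\sum_Ju^J$ with
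\begin{equation}\label{eq:uJ}
\sum_J\int\|u^J(\cdot,\zeta)\|_{p,J}^p\,d\zeta\lesssim L^\eps\|f\|_p^p.
\end{equation}

Since $u^J$ has mean zero in each variable of $J$, we have $C_{q_I,\la}u^J=0$ unless $J\subset I$. With $I'=I\setminus J$ this yields
\[
\sigma_\la*b_\la*u=\sum_{I'\in\cI}\sum_Jh^{I'}_{J,\la},\qquad h^{I'}_{J,\la}=w_{J\cup I'}\,\sigma_\la*C_{q_Jq_{I'},\la}u^J,
\]
where $J$ ranges over the sets disjoint from $I'$ with $J\cup I'\in\cI$.

Fix $I'$. For fixed $\zeta$ and $z_{I'}$, the function $h^{I'}_{J,\la}$ belongs to $\cV_J$. Under $\mu_\zeta$ the variable $z_{I'}$ is uniform, and the conditional measure is $(s+1)$-uniform for our family of sets $J$. So Lemma \ref{lem:type} applies, and its right-hand side involves only Haar measure. We may then use \eqref{eq:SWW} in $\zeta$, and obtain
\begin{multline}\label{eq:aftertype}
\iint\max_{\la\in\La'}\Big|\sum_Jh^{I'}_{J,\la}\Big|^pd\mu_\zeta\,d\zeta\\
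\lesssim L^\eps(\#\La')^{p/s}\sum_J\int\big\|\sup_{\la\in\La}|C_{q_Jq_{I'},\la}u^J(\cdot,\zeta)|\big\|_{L^p(\Omega)}^p\,d\zeta.
\end{multline}

Let $v=u^J(\cdot,\zeta)$. Replace the supremum over the class $a$ of $\la$ modulo $q_J$ by an $\ell^p$ sum. For fixed $z_J$, use $p\le2$ and \eqref{eq:L2} in the other variables. Letting $C_{q_J,a}$ act in $z_J$ only, we get
\[
\big\|\sup_{\la\in\La}|C_{q_Jq_{I'},\la}v|\big\|_p^p\lesssim q_{I'}^{(1-\frac d2)p}\,N(\La,q_J)\max_a\|C_{q_J,a}v\|_{p,J}^p.
\]
By the Marcinkiewicz--Zygmund theorem, \eqref{eq:Lp} extends to Hilbert space valued functions. Thus
\[
\|C_{q_J,a}v\|_{p,J}^p\lesssim L^\eps q_J^{-(d-1)(p-1)}\|v\|_{p,J}^p,
\]
and by \eqref{eq:single} this gain compensates for $N(\La,q_J)$. In view of \eqref{eq:uJ}, the $p$-th root of \eqref{eq:aftertype} is
\[
\lesssim L^{C\eps}(\#\La')^{1/s}\,q_{I'}^{1-d/2}\,\|f\|_p.
\]
The sum over $I'$ converges because $d\ge5$. The claim follows from \eqref{eq:out} after renaming $\eps$.
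\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Let $p_0=1+\max\{\frac\beta{d-1},\alpha_\La\}$. By Lemma \ref{lem:nu}, $p_0\le\frac{d-1}{d-2}<2$. Lemma \ref{lem:onecenter}(ii) and Proposition \ref{prop:nec} show that $p(\La)\ge p_0$.

For $d\ge6$ we have $p_0\le\frac54<\frac43\le p_*$. Fix $p\in(p_0,p_*)$ and $\eps>0$. (For $d=5$ such $p$ exists when $p_0<6/5$, and the rest of the proof is unchanged.) Given an integer $L\ge2$ and an even $s\ge p'$, put
\[
W=L!,\qquad\rho_0=L^{s+2},\qquad\rho_1=W\rho_0.
\]
We split $\La$ into three parts.
\begin{enumerate}[(a)]
\item There are $O_s((\log L)^C)$ elements $\la<\rho_0^4$. Each $A_\la$ is a contraction on $\ell^p$, so their maximal operator has norm $O_s(L^\eps)$.
\item There are $O_s(L^{2C})$ elements with $\rho_0^4\le\la<\rho_1^4$, where $C$ is the constant in the definition of thinness. Choose $s\ge2C/\eps$. For these $\la$ use \eqref{eq:model} with $\cQ=\{1,\dots,L\}$ and $\rho=\rho_0$, and apply Proposition \ref{prop:inter}.
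\item For $\la\ge\rho_1^4$ use \eqref{eq:model} with $\cQ$ the divisors of $W$ and $\rho=\rho_1$, and apply Proposition \ref{prop:large}.
\end{enumerate}
In (b) and (c) the error $k_\la-B_\la$ is controlled by Lemma \ref{lem:approx}. Altogether, for finitely supported $f\ge0$ we have $M_\La f\le F_1+F_2$ with
\[
\|F_1\|_p\lesssim L^{2\eps}\|f\|_p,\qquad\|F_2\|_2\lesssim L^{-1/2}\|f\|_2.
\]
Let $f=\one_F$ and $0<t<1$, and take $L=\lceil t^{-2}\rceil$. Then
\[
\#\{M_\La\one_F>t\}\lesssim\big(L^{2\eps p}t^{-p}+L^{-1}t^{-2}\big)\#F\lesssim t^{-p(1+4\eps)}\,\#F.
\]
For $t\ge1$ the set on the left is empty. So $M_\La$ is of restricted weak type at the exponent $p(1+4\eps)$, which can be taken arbitrarily close to $p_0$. Interpolation with the trivial $\ell^\infty$ bound shows that $M_\La$ is bounded on $\ell^r(\Z^d)$ for all $r>p_0$. The second formulation of the theorem follows from Lemma \ref{lem:nu}. \qed

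\end{document}
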